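\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\cc}{\mathsf c}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\operatorname{SL}}
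\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quasimodularity of characters]{Quasimodularity of characters of quasi-lisse vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every genus-one trace function of a simple ordinary module over a quasi-lisse vertex operator superalgebra is a finite sum of quasimodular forms for a congruence subgroup. The flavored trace functions continue meromorphically and are given by a formula of Weyl--Kac type, whose numerator is a finite combination of derivatives of theta series. No semisimplicity is assumed. The results apply at all levels in the classification of Adamovi\'c, Dai and Sun, and to every $C_2$-cofinite vertex operator algebra of CFT type. The main step is the logarithmic case of the unbounded denominators conjecture, left open by Calegari, Dimitrov and Tang: an integral $q$-series whose translates under $\SL_2(\Z)$ span a finite-dimensional space is a sum of quasimodular forms for a congruence subgroup.
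\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $V$ be a quasi-lisse vertex operator superalgebra and let $M$ be a simple ordinary $V$-module. This paper determines what kind of function the character of $M$ is. Our main results, Theorems~\ref{thm:main} and~\ref{thm:flavored}, say that it is a finite sum of quasimodular forms for a congruence subgroup, and that its flavored version has a formula of Weyl--Kac type. Both results hold for all genus-one trace functions of $M$.

Arakawa and Kawasetsu \cite{AK} introduced quasi-lisse vertex algebras and proved that their ordinary characters satisfy modular linear differential equations. See \cite{Li} for superalgebras. Such an equation places the character in a finite-dimensional representation of $\SL_2(\Z)$. It does not say which representations occur, and the solutions of a general equation of this kind are unrelated to modular forms. Adamovi\'c, Dai and Sun \cite{ADS} have now found all noncritical levels at which $L_k(\g)$ is quasi-lisse, and they propose these algebras as examples for the study of modularity. We settle the nature of the characters for all of their examples, as part of a theorem that uses only the quasi-lisse condition.

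There are two earlier results of this strength, and both need semisimplicity. For a rational, $C_2$-cofinite, self-dual vertex operator algebra, Dong, Lin and Ng \cite{DLN} proved that Zhu's representation \cite{Zhu} has a congruence kernel. Their proof uses the modular tensor category of modules. Calegari, Dimitrov and Tang \cite{CDT} proved the unbounded denominators conjecture, together with its vector-valued form when $\tau\mapsto\tau+1$ acts semisimply. That hypothesis fails for logarithmic $C_2$-cofinite algebras \cite{Mi04}, and already for $L_{-2}(D_4)$. In the last section of \cite{CDT} they ask whether quasimodular forms account for all integral components of the logarithmic vector-valued modular forms of Knopp and Mason \cite{KM}. Theorem~\ref{thm:arith} answers this affirmatively.

Further motivation comes from four-dimensional $\mathcal N=2$ superconformal field theories. The Schur index of such a theory is the supercharacter of a vertex algebra \cite{BLLPRvR}, which is conjectured to be quasi-lisse \cite{BR}. Quasimodular closed forms have been computed in many families, see \cite{AK,KW,BRS,PP}. Our theorems show that such a closed form exists whenever the vertex algebra is quasi-lisse.

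Recently, Arakawa, van Ekeren and Li \cite{AvEL} proved modular invariance of flavored trace functions of quasi-lisse algebras under an additional rationality hypothesis. We make no such hypothesis, and we identify the functions themselves.

\subsection{Notation and scope}\label{sec:notation}
Write $\Gamma=\SL_2(\Z)$ and $q^\delta=e^{2\pi\ii\delta\tau}$ for $\tau\in\HH$. The bottom row of $\gamma\in\Gamma$ is $(c,d)$, and $s=c\tau+d$. The functions $\eta,\Delta,j,E_2,E_4,E_6$ have their usual meanings, with constant term one for the Eisenstein series. A \emph{modular form} has integral weight, is holomorphic on $\HH$, and is meromorphic at the cusps. A \emph{quasimodular form} of weight $w$ and depth at most $p$ for $\Gamma(N)$ is a sum $f=\sum_{l=0}^p g_lE_2^l$, where $g_l$ is a modular form of weight $w-2l$ for $\Gamma(N)$. It satisfies
\begin{equation}\label{eq:quasi}
 f(\gamma\tau)=\sum_{l=0}^p g_l(\tau)\,s^{w-l}\Bigl(sE_2(\tau)+\frac{6c}{\pi\ii}\Bigr)^l,
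 \qquad\gamma\in\Gamma(N).
\end{equation}
If $p\le w$, this is a homogeneous polynomial of degree $w$ in $(c,d)$. A holomorphic function $f$ on $\HH$ is \emph{$\Gamma$-finite} if the functions $f\circ\gamma$ span a finite-dimensional space. It suffices to test this on a subgroup of finite index.

Throughout, $V=\bigoplus_{n\in\frac12\Z_{\ge0}}V_n$ is a finitely strongly generated vertex operator superalgebra with $V_0=\C\one$ and central charge $\cc$. Parity and weight are independent, and $V$ need not be simple. We call $V$ \emph{quasi-lisse} if $X_V=(\operatorname{Spec}R_V)_{\rm red}$, where $R_V=V/C_2(V)$, has finitely many symplectic leaves. Modules are $\Z/2$-graded. A module is \emph{ordinary} if $L_0$ is diagonalizable, with finite-dimensional eigenspaces and real parts of the eigenvalues bounded below.

Following \cite{Zhu}, set
$$
 Y[a,u]=Y(e^{uL_0}a,e^u-1)=\sum_n a[n]u^{-n-1},\qquad
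 \widetilde\omega=\omega-\tfrac{\cc}{24}\one .
$$
This is a second vertex operator superalgebra structure on $V$. It is isomorphic to the first by an operator $\exp(\sum_{k>0}c_kL_k)$ with $c_k\in\Q$. Its Virasoro modes are $L[n]$ and its weight spaces are $V_{[n]}$.

Fix a simple ordinary module $M$ and the following data.
\begin{enumerate}
\item Even primary vectors $h_1,\ldots,h_r\in V_1$, $r\ge0$, with $h_{i(0)}h_l=0$, whose zero modes are diagonalizable on $V$ and $M$ with integer eigenvalues. Define the symmetric matrix $B$ by $h_{i(1)}h_l=B_{il}\one$.
\item An automorphism $g$ of $V$ of finite order fixing $\omega$ and the $h_i$, with a compatible even action of finite order on $M$.
\end{enumerate}
Identify $z\in\C^r$ with $\sum z_ih_i$, and write $y^\mu=e^{2\pi\ii\mu\cdot z}$. The trace functions are
\begin{equation}\label{eq:trace}
 Z_M(v;\tau,z)=\str_M\,o(v)\,g\,e^{2\pi\ii z_{(0)}}q^{L_0-\cc/24},\qquad v\in V,
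\end{equation}
where $o(v)$ is the weight-preserving mode. It is zero for weights in $\frac12+\Z$. For $v=\one$ we get the supercharacter when $g=1$, and the character when $g$ is the parity automorphism.

We do not treat pseudo-traces or modules that are not ordinary, and we give no bound for the level of the congruence subgroup.

\subsection{Quasimodularity of trace functions}
\begin{theorem}\label{thm:main}
Let $V$ be quasi-lisse and $r=0$. Then $\cc$ and the conformal weights of $M$ are rational, and $Z_M(v;\tau)$ converges on $\HH$. There are integers $N\ge1$ and $p\ge0$ such that, for every $n\in\Z_{\ge0}$ and $v\in V_{[n]}$,
$$
 Z_M(v;\tau)=\sum_{w=0}^pZ_w(v;\tau),
$$
where $Z_w(v;\tau)$ is a quasimodular form for $\Gamma(N)$ of weight $n+w$ and depth at most $w$.
\end{theorem}

For the flavored statement, let
$$
 \varphi(\tau,x)=(e^{\pi\ii x}-e^{-\pi\ii x})^2\prod_{n\ge1}
 \frac{(1-q^ne^{2\pi\ii x})^2(1-q^ne^{-2\pi\ii x})^2}{(1-q^n)^4}
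$$
be the weak Jacobi form of weight $-2$ and index one \cite{EZ}. A \emph{quasi-polynomial} on $\Z^r$ is a function that is polynomial on each coset of a sublattice of finite index.

\begin{theorem}\label{thm:flavored}
Let $V$ be quasi-lisse. Then $B$ has rational entries. For every $v\in V$, the series \eqref{eq:trace} converges when $\Im z/\Im\tau$ is near zero. It continues meromorphically to $\HH\times\C^r$, and
\begin{equation}\label{eq:weylkac}
 Z_M(v;\tau,z)=\frac{1}{\eta(\tau)^r\prod_{l=1}^{\ell}\varphi(\tau,\alpha_l\cdot z)}
 \sum_{i=1}^{e}f_i(\tau)\sum_{\mu\in\Z^r}p_i(\mu)\,q^{Q(\mu)}y^\mu .
\end{equation}
Here $\alpha_l\in\Z^r\setminus\{0\}$, the matrix $B'=B+2\sum_l\alpha_l\alpha_l^{\mathsf t}$ is positive definite, and $Q(\mu)=\frac12\mu^{\mathsf t}B'^{-1}\mu$. The $p_i$ are quasi-polynomials, and the $f_i$ are quasimodular forms for a congruence subgroup.
\end{theorem}

Both theorems rest on the following arithmetic result.

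\begin{theorem}\label{thm:arith}
Let $f$ be holomorphic on $\HH$, with expansion in $\Z(\!(q^{1/N})\!)$ for some $N$. Then $f$ is $\Gamma$-finite if and only if it is a finite sum of quasimodular forms for a congruence subgroup, each of depth at most its weight.
\end{theorem}

No growth condition is imposed on the translates of $f$. If $f$ is a component of a vector-valued modular form of integral weight $k$, for an arbitrary representation of $\Gamma$, then $f/\eta^{2k}$ is $\Gamma$-finite. Thus every such component with an integral expansion is a sum of quasimodular forms for a congruence subgroup. The proof uses the scalar theorem of \cite{CDT} and does not reprove it.

\begin{corollary}
Let $k$ be one of the levels listed in \cite[Theorem~1.1]{ADS}. The flavored character of every simple ordinary $L_k(\g)$-module has the form \eqref{eq:weylkac}. Theorem~\ref{thm:main} applies to $L_k(\g)$ and to every nonzero graded quotient of a Drinfeld--Sokolov reduction $H_f^0(L_k(\g))$ with its Dynkin grading.
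\end{corollary}
\begin{proof}
The algebra $L_k(\g)$ is quasi-lisse by \cite{ADS}, and we take the simple coroots for the $h_i$. The associated variety of the reduction is the intersection of $X_{L_k(\g)}$ with the Slodowy slice \cite{Ar}. It has finitely many leaves, as does each closed Poisson subvariety.
\end{proof}

\begin{example}
The character of $L_{-2}(D_4)$ is $(E_2E_4-E_6)/(720\eta^{10})$, see \cite{AK}. It has weight one and depth one. The character of the even part of one pair of symplectic fermions is $\frac12\bigl(\eta(2\tau)^2/\eta(\tau)^2+\eta(\tau)^2\bigr)$, with components of weights zero and one. Hence positive depth and mixed weight both occur.
\end{example}

\subsection{How we prove the arithmetic theorem}
An integral series converging in the unit disc lies exactly on the boundary of the classical arithmetic criteria for algebraic dependence. In \cite{CDT}, finite local monodromy gives a continuation to a larger disc. Logarithms destroy that continuation. In Section~\ref{sec:rank} we use instead a recurrence of order $k$ along a second parabolic element. It yields a rank bound that is polynomial in $k$. Consequently the ring of \emph{all} integral $\Gamma$-finite functions has finite transcendence degree.

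The complex span of this ring is stable under $\tau\mapsto a\tau+b$ for rational $a>0$ and $b$. In Section~\ref{sec:monodromy} we deduce that the Lie algebra of its monodromy group is finite dimensional and is normalized by $\SL_2(\Q)$. This forces the monodromy to be algebraic on a subgroup of finite index. The scalar theorem then gives the congruence property.

The method of auxiliary functions comes from Andr\'e \cite{An89} and \cite{CDT}, and the idea of exploiting the substitutions $\tau\mapsto a\tau$ is also taken from \cite{CDT}. The use of just one additional parabolic element is suggested by the twisting-free converse theorem that Dimitrov has announced in lectures. We use no statement from that announcement.

\subsection{How we pass to vertex algebras and flavored characters}
Section~\ref{sec:blocks} gives a linear differential system of finite rank for the trace functions. Section~\ref{sec:integral} proves that the Fourier coefficients of $Z_M(v)$ lie in a finitely generated subgroup of $\C$. This is clear for characters, but for general $v$ it requires an integral form of $M$. Theorem~\ref{thm:main} follows.

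In Section~\ref{sec:flavored}, integrality is used again to show that the flavored trace functions have no monodromy around their singularities. Their theta coefficients are then integral and $\Gamma$-finite, so Theorem~\ref{thm:arith} applies to them.

\section{A rank bound for integral \texorpdfstring{$q$}{q}-series}\label{sec:rank}
We bound the rank of a module of integral series subject to one recurrence, and deduce bounds on growth and transcendence degree. Set
$$
 T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
 U=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
 \partial=\frac{E_4E_6}{\Delta}\,q\frac d{dq}=-j(j-1728)\frac d{dj}.
$$
The derivation $\partial$ commutes with $f\mapsto f\circ\gamma$. Let $\cR$ be the ring of $\Gamma$-finite functions with expansion in some $\Z(\!(q^{1/N})\!)$. Its complex span $\cR_\C$ is stable under $\partial$.

For $P=X^k+p_1X^{k-1}+\cdots+p_k\in\C[X]$ with $k\ge1$, let $\cR(N,P)$ be the $\Z[j]$-module of holomorphic functions $f$ on $\HH$, with expansion in $\Z(\!(q^{1/N})\!)$, such that
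\begin{equation}\label{eq:recurrence}
 f+\sum_{l=1}^kp_l\,f\circ U^{-Nl}=0.
\end{equation}

\begin{proposition}\label{prop:rank}
The rank of $\cR(N,P)$ over $\Z[j]$ is at most $CN^7k^6$, where $C$ is an absolute constant.
\end{proposition}
\begin{proof}
Put $x=q^{1/N}$, $\delta=1/(10Nk)$ and $\epsilon=\delta^3/4$. A point with $\Im\tau=\epsilon$ has an image of height at most $1/\epsilon$ in the standard fundamental domain. Hence $\log|j|\le C_0/\epsilon$ on this line, for an absolute constant $C_0>0$.

Suppose $f_1,\ldots,f_m\in\cR(N,P)$ are independent over $\Z[j]$, with $m=2(N+1+m')$ and $m'\ge1$. Let $D$ be a large integer. All implied constants below are independent of $D$.

First, we construct an auxiliary function. The $mD$ functions $j^if_l$, $0\le i<D$, involve only powers $x^\nu$ with $\nu\ge-(N+1)D$. By Cauchy's estimate on $\Im\tau=\epsilon$, their coefficients with $\nu<m'D$ have absolute value at most $e^{L+O(1)}$, where
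$$
 L=2\pi m'D\epsilon/N+C_0D/\epsilon .
$$
There are $mD/2$ such exponents $\nu$. Siegel's lemma gives integers $b_{il}$, not all zero and of absolute value at most $e^{L+O(\log D)}$, such that
$$
 F=\sum_{i,l}b_{il}j^if_l=x^nH(x),\qquad n\ge m'D,\qquad H(0)\in\Z\setminus\{0\}.
$$
Here $H$ is holomorphic in the unit disc. Let $S$ be the maximum of $|H|$ on $\Im\tau\ge\epsilon$. The maximum principle and $m'D\le n$ give
\begin{equation}\label{eq:sup}
 \log S\le4\pi n\epsilon/N+2C_0D/\epsilon+O(\log D).
\end{equation}

Second, we improve this bound on a segment. Let $\tau=\delta(t+\ii)$ with $1\le t\le2$, and let $\tau_l=\tau/(1-Nl\tau)$ for $1\le l\le k$. With $\xi=Nl\delta\le1/10$,
$$
 |1-Nl\tau|^2=1-2\xi t+\xi^2(t^2+1)\le1-\xi\le1-N\delta .
$$
Thus $\Im\tau_l\ge\delta+N\delta^2$, and $|x(\tau_l)/x(\tau)|\le e^{-2\pi\delta^2}$. The function $F$ satisfies \eqref{eq:recurrence}. On the segment we therefore have $|H|\le O(1)\,e^{-2\pi n\delta^2}S$.

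Finally, the segment is a proportion $\delta/N$ of the circle in the $x$-disc given by $\Im\tau=\delta$. Subharmonicity of $\log|H|$ yields
$$
 0\le\log|H(0)|\le\log S-2\pi n\delta^3/N+O(1).
$$
With \eqref{eq:sup}, this gives $\pi n\delta^3/N\le8C_0D\delta^{-3}+O(\log D)$. Letting $D\to\infty$, we obtain $m'\le8C_0N\delta^{-6}/\pi$.
\end{proof}

Let $\cO$ be the ring of germs at $\ii\infty$ of polynomials in $\tau$ whose coefficients are convergent Laurent series in some $q^{1/N}$. An element of $\cO$ with an integer period has degree zero in $\tau$.

We use the theorem of Chudnovsky and Katz on $G$-functions, see \cite[Section~3]{An00}, in the following form. If $K$ is a positive integer and a convergent series in $\Z[[t/K]]$ satisfies a linear differential equation over $\Q(t)$, then its equation of least order has only regular singular points, with rational exponents.

\begin{lemma}\label{lem:cusp}
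If $f\in\cR$ and $\gamma\in\Gamma$, then $f\circ\gamma\in\cO$.
\end{lemma}
\begin{proof}
Let $f\in\Z(\!(q^{1/N})\!)$ be nonzero. Let $P$ be the characteristic polynomial of composition with $U^N$ on the span of the translates of $f$. All the functions $(N\partial)^nf$ lie in $\cR(N,P)$. By Proposition~\ref{prop:rank}, $f$ satisfies a linear differential equation over $\Q(j)$.

Set $t=j^{-1/N}$. Since $1/j\in q(1+q\Z[[q]])$ and $(1+X)^{1/N}\in\Z[[X/N^2]]$, the series $q^{1/N}/t$ is a unit of $\Z[[t/N^2]]$. Hence $t^nf\in\Z[[t/N^2]]$ for some $n$, and the theorem just quoted applies. The germ of $f\circ\gamma$ at $\ii\infty$, written in a suitable branch of $t$, is an analytic continuation of $f$. It is therefore a finite sum of terms $t^e(\log t)^lH(t)$, with $e\in\Q$ and $H$ holomorphic at zero. Such terms lie in $\cO$.
\end{proof}

\begin{corollary}\label{cor:trdeg}
The transcendence degree of $\cR_\C$ over $\C$ is at most seven.
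\end{corollary}
\begin{proof}
Take $f_1,\ldots,f_7\in\cR$. By Lemma~\ref{lem:cusp}, $T$ is quasi-unipotent on the span of their translates. So is $U$, which is conjugate to $T^{-1}$. Choose $N,e$ such that $f_i\in\Z(\!(q^{1/N})\!)$ and $f_i\circ U^{Nn}$ is polynomial in $n$ of degree at most $e$. Every monomial of degree at most $D$ in the $f_i$ lies in $\cR(N,(X-1)^{eD+1})$, which has rank $O(D^6)$. There are $\binom{D+7}7$ such monomials. Hence the $f_i$ are algebraically dependent over $\C(j)$.
\end{proof}

\section{Monodromy of integral \texorpdfstring{$q$}{q}-series}\label{sec:monodromy}
We first determine the monodromy of $\cR_\C$ up to finite index, then extract modular forms and apply \cite{CDT}. The group $\SL_2(\Q)$ acts on functions by $\rho(\beta)f=f\circ\beta^{-1}$. Set $\cF=\sum_{\gamma\in\Gamma}\rho(\gamma)\cR_\C$.

\subsection{The Lie algebra of the monodromy group}
\begin{lemma}\label{lem:stable}
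The space $\cF$ is stable under $\SL_2(\Q)$.
\end{lemma}
\begin{proof}
Since $\SL_2(\Q)$ commensurates $\Gamma$, it preserves $\Gamma$-finiteness. For $f\in\cR$ and rational $a>0$, it follows that $f(a\tau)\in\cR$. The subseries of $f$ supported on an arithmetic progression of exponents is a linear combination of rational translates of $f$. It is thus $\Gamma$-finite and lies in $\cR$. Conversely, each $f(\tau+b)$ with $b\in\Q$ is a linear combination of such subseries. So $\cR_\C$ is stable under the upper triangular subgroup. Every element of $\SL_2(\Q)$ is the product of an element of $\Gamma$ and an upper triangular matrix, which proves the lemma.
\end{proof}

In this section, $W$ ranges over the subspaces of $\cF$ spanned by the $\Gamma$-orbits of finitely many elements of $\cR_\C$. They are finite dimensional and exhaust $\cF$. Let $G_W$ be the Zariski closure of $\rho(\Gamma)$ in $\GL(W)$, and let $\fa_W$ be its Lie algebra. For $W\subset W'$, restriction $\fa_{W'}\to\fa_W$ is surjective.

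\begin{proposition}\label{prop:lie}
There is a subspace $W_0$ such that $\fa_W\to\fa_{W_0}$ is an isomorphism for all $W\supset W_0$. The resulting finite-dimensional Lie algebra $\fa\subset\operatorname{End}\cF$ is normalized by $\rho(\SL_2(\Q))$.
\end{proposition}
\begin{proof}
Let $\mathbf f=(f_1,\ldots,f_n)$ be a tuple in $W\cap\cR_\C$. We claim that $\dim G_W\mathbf f\le7$. Choose $\tau_0$ with $E_4E_6(\tau_0)\ne0$. For large $e$, the linear map $W^n\to\C^{ne}$ given by the values of $1,\partial,\ldots,\partial^{e-1}$ at $\tau_0$ is injective. It sends $\mathbf f\circ\gamma$ to $(\partial^lf_i(\gamma\tau_0))_{i,l}$. By Corollary~\ref{cor:trdeg}, the image of $\tau\mapsto(\partial^lf_i(\tau))_{i,l}$ lies in a variety of dimension at most seven. This proves the claim.

The number $\dim G_W\mathbf f=\dim\fa_W\mathbf f$ does not depend on $W$. Choose $\mathbf f$ for which it is maximal, and choose $W_0$ containing its entries. Let $W\supset W_0$, and let $\mathfrak n$ be the kernel of $\fa_W\to\fa_{W_0}$. For $f\in W\cap\cR_\C$, maximality shows that $\mathbf f$ and $(\mathbf f,f)$ have the same annihilator in $\fa_W$. Hence $\mathfrak nf=0$. Since $\Gamma$ normalizes $\mathfrak n$, we get $\mathfrak nW=0$. This proves the first assertion.

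The Lie algebra of a Zariski closure does not change on passing to a subgroup of finite index. An operator $X$ on $\cF$ therefore belongs to $\fa$ exactly when it has the following property. Whenever a subgroup $\Gamma'\subset\SL_2(\Q)$ commensurable with $\Gamma$ preserves a finite-dimensional subspace of $\cF$, the operator $X$ preserves that subspace and acts on it by an element of the Lie algebra of the Zariski closure of $\rho(\Gamma')$. This property is invariant under conjugation by $\SL_2(\Q)$.
\end{proof}

The next lemma is classical, see \cite{St}. Its proof is short, so we recall it.

\begin{lemma}\label{lem:rational}
Every finite-dimensional complex representation $\varpi$ of $\SL_2(\Q)$ extends to an algebraic representation of $\SL_2(\C)$.
\end{lemma}
\begin{proof}
Let $u^\pm(t)$ be the elementary matrices. Each is conjugate to its fourth power. The eigenvalues of $\varpi(u^\pm(t))$ are therefore roots of unity of order dividing an integer $e$ that depends only on $\dim\varpi$. Thus $\varpi(u^\pm(t))=\varpi(u^\pm(t/e))^e$ is unipotent, and it equals $\exp(tX^\pm)$ for fixed nilpotent operators $X^\pm$. A matrix with diagonal entries $a,d$ and lower left entry $c\ne0$ is $u^+((a-1)/c)\,u^-(c)\,u^+((d-1)/c)$. So $\varpi$ is given by a morphism on this open set. Its translates cover $\SL_2$, and the morphisms agree on overlaps by density of rational points.
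\end{proof}

\begin{proposition}\label{prop:monodromy}
Let $W\supset W_0$. There are an algebraic representation $\iota$ of $\SL_2(\C)$ on $W$ and a representation $\chi$ of $\Gamma$ on $W$ with finite image, commuting with $\iota$, such that $\rho(\gamma)=\iota(\gamma)\chi(\gamma)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:lie} and Lemma~\ref{lem:rational}, the adjoint action of $\Gamma$ on $\fa\cong\fa_W$ extends to an algebraic representation $\varpi$ of $\SL_2(\C)$. Zariski density of $\Gamma$ gives $\Ad(G_W)=\varpi(\SL_2(\C))$. Thus $\operatorname{ad}\fa=d\varpi(\mathfrak{sl}_2)$. By Levi's theorem, $d\varpi$ lifts to a homomorphism $\mathfrak{sl}_2\to\fa$. Integrate it to $\iota:\SL_2(\C)\to G_W^\circ$, so that $\Ad\circ\,\iota=\varpi$.

The element $\chi(\gamma)=\iota(\gamma)^{-1}\rho(\gamma)$ centralizes $\fa$, hence $G_W^\circ$. It follows that $\chi$ is a homomorphism. The intersection of its image with $G_W^\circ$ is central and of finite index in that image. By Schur's theorem, the commutator subgroup of the image is finite. The abelianization of $\Gamma$ is also finite, so the image is finite.
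\end{proof}

\subsection{The congruence property}
We use \cite[Theorem~1.0.1]{CDT}: a modular form for a subgroup of finite index in $\Gamma$, with expansion in $\Z(\!(q^{1/N})\!)$, is modular for a congruence subgroup. A pole at $\ii\infty$ is removed by multiplying by a power of $\Delta$. For $\sigma\in\Aut(\C)$, write $F^\sigma$ for the series obtained by applying $\sigma$ to the coefficients of $F$.

\begin{lemma}\label{lem:conjugates}
Let $F=\sum_{l=1}^nc_lu_l$, where the $u_l$ are formal series with integer coefficients and the $c_l\in\C$ are linearly independent over $\Q$. Then each $u_l$ is a finite linear combination of series $F^\sigma$.
\end{lemma}
\begin{proof}
The span of the vectors $(\sigma c_1,\ldots,\sigma c_n)$ is stable under $\Aut(\C)$, so it is defined over $\Q$. It lies in no rational hyperplane. Hence it is $\C^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
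One implication follows from \eqref{eq:quasi}. For the other, let $f\in\cR$ and choose $W\supset W_0$ containing $f$. By Proposition~\ref{prop:monodromy},
$$
 W^*=\bigoplus_{w\ge0}\Sym^w(\C^2)\otimes A_w,
$$
where $\Gamma$ acts on each $A_w$ through a finite quotient. Evaluation defines a holomorphic map $\ev:\HH\to W^*$ with $\ev(\gamma\tau)=\gamma\ev(\tau)$. Its components lie in $\cO$ by Lemma~\ref{lem:cusp}.

First, we write $f$ as a polynomial in $E_2$. The vectors
$$
 e_1=\binom\tau1,\qquad e_2=E_2e_1+\frac6{\pi\ii}\binom10
$$
have constant nonzero determinant. They satisfy $e_1(\gamma\tau)=s^{-1}\gamma e_1(\tau)$ and $e_2(\gamma\tau)=s\gamma e_2(\tau)$. Write
$$
 \ev=\sum_w\sum_{l=0}^we_1^{w-l}e_2^l\otimes G_{w,l}.
$$
Then $G_{w,l}$ is an $A_w$-valued modular form of weight $w-2l$. It is meromorphic at the cusp because its components are periodic elements of $\cO$. A power of $T$ fixes $f$ and lies in $\ker\chi$, so $f$ is fixed by $\iota$ of the upper unipotent subgroup. As a functional on $\Sym^w(\C^2)\otimes A_w$, it is therefore $y_2^w\otimes a_w$, where $y_2$ is the second coordinate on $\C^2$ and $a_w\in A_w^*$. Since $y_2(e_1)=1$ and $y_2(e_2)=E_2$,
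\begin{equation}\label{eq:components}
 f=\sum_w\sum_{l=0}^wg_{w,l}E_2^l,\qquad g_{w,l}=a_w(G_{w,l}).
\end{equation}
Each $g_{w,l}$ is a modular form of weight $w-2l$ for a subgroup of finite index.

Second, we bound the denominators of $g_{w,l}$. The form $\psi=E_4^2E_6/\Delta$ has weight two, so $\Phi=e_1^w\otimes\psi^lG_{w,l}$ satisfies $\Phi(\gamma\tau)=\gamma\Phi(\tau)$. The Wronskian of a basis of $W$ is nonzero. Hence $\Phi=\sum_{n<\dim W}r_n\partial^n\ev$ with meromorphic coefficients $r_n$. By Cramer's rule, $r_n$ is a quotient of two determinants in $\cO$ that transform by the same character of $\Gamma$. These determinants are periodic, so $r_n\in\C(j)$. Pair with $f$ and clear denominators. For a nonzero polynomial $P$, we obtain
$$
 G:=P(j)\psi^lg_{w,l}\in\cR_\C .
$$

Finally, write $G=\sum c_iu_i$ with $u_i\in\cR$ and the $c_i$ independent over $\Q$. The function $G/\eta^{2w}$ has weight zero, so it is algebraic over $\C(j)$. The same holds for the conjugate series $G^\sigma/\eta^{2w}$, and therefore for $u_i/\eta^{2w}$ by Lemma~\ref{lem:conjugates}. The $\Gamma$-orbit of $u_i/\eta^{2w}$ is then finite. So $u_i$ is a modular form of weight $w$ for a subgroup of finite index, with an integral expansion. By \cite{CDT}, it is modular for a congruence subgroup. The same then holds for $G$ and $g_{w,l}$, and \eqref{eq:components} proves the theorem.
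\end{proof}

\section{Differential equations for trace functions}\label{sec:blocks}
From now on $V$ is quasi-lisse. We derive a differential system for $Z_M$ and prove its covariance under the Jacobi group. The method is Zhu's \cite{Zhu}. Twisted recursions appear in \cite{DLM,MTZ}, and related flavored systems in \cite{Mi00,AvEL}. We give the proofs because we need the position and order of the poles, without any rationality hypothesis.

\subsection{Conformal blocks}
Let $m$ be an even multiple of the order of $g$. A parity-homogeneous vector $a$ has \emph{type} $(\alpha,\epsilon_1,\epsilon_2)$ if
$$
 z_{(0)}a=(\alpha\cdot z)a,\qquad e^{2\pi\ii L_0}a=\epsilon_1a,\qquad ga=\epsilon_2a .
$$
It is \emph{neutral} if its type is $(0,1,1)$. Put $\theta=\epsilon_2e^{2\pi\ii\alpha\cdot z}$. Choose $n_0$ such that $V^\circ=\bigoplus_{n\le n_0}V_{[n]}$ strongly generates the square-bracket structure. Let $\Sigma$ consist of the vectors $m\alpha$, for the nonzero $\alpha$ occurring in $V^\circ$. Define
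$$
 \cD=\bigcup_{\alpha\in\Sigma}\{(\tau,z):\alpha\cdot z\in\Z+\Z\tau\},\qquad
 \Omega=(\HH\times\C^r)\setminus\cD .
$$
The components of $\cD$ are affine hyperplanes. For $r=0$ we have $\Omega=\HH$.

Call a meromorphic function $f(u)$ a \emph{test function} for $a$ at $(\tau,z)$ if its poles lie in $2\pi\ii(\Z+\Z\tau)$ and
$$
 f(u+2\pi\ii)=\epsilon_1f(u),\qquad f(u+2\pi\ii\tau)=\theta f(u).
$$
For neutral $a$, the test functions are spanned by $1$ and the derivatives of positive order of
$$
 P_0(u)=\frac12\coth\frac u2-\sum_{n\ge1}\frac{q^n(e^{nu}-e^{-nu})}{1-q^n}
 =\zeta(u)+\frac{E_2}{12}u,
$$
where $\zeta$ is the Weierstrass function of that lattice. For nonneutral $a\in V^\circ$ and $(\tau,z)\in\Omega$, there is no nonzero holomorphic test function. The test functions are spanned by the derivatives of all orders of
$$
 P_a(u)=\frac{e^{\nu u}}{e^u-1}-\sum_{n<\nu}\frac{e^{nu}}{1-\theta^{-1}q^n}
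 -\sum_{n\ge\nu}\frac{\theta^{-1}q^ne^{nu}}{1-\theta^{-1}q^n},
$$
where $\nu\in\{\frac12,1\}$ satisfies $e^{2\pi\ii\nu}=\epsilon_1$, and $n\in\nu+\Z$. The Laurent coefficients of $P_a$ at $u=0$ are holomorphic on $\Omega$ and have at most simple poles along $\cD$. For neutral $a$, set $a*v=\Res_uP_0(u)Y[a,u]v$.

A \emph{block} on an open subset of $\Omega$ is a linear map $\phi$ from $V$ to holomorphic functions on that subset such that
\begin{align}
 &\phi\bigl(\Res_uf(u)Y[a,u]v\bigr)=0,\label{eq:B1}\\
 &\frac1{2\pi\ii}\partial_{z_i}\phi(v)=\phi(h_i*v),\qquad
 \frac1{2\pi\ii}\partial_\tau\phi(v)=\phi(\widetilde\omega*v).\label{eq:B2}
\end{align}
These identities are imposed at every point, for all $v\in V$, all $a\in V^\circ$ having a type, and all test functions $f$ for $a$.

The following lemma is an equivariant form of the theorem of Etingof and Schedler \cite{ES} used in \cite{AK}. The argument is theirs.

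\begin{lemma}\label{lem:finite}
Let $K\subset V$ be spanned by the vectors $a[-k]v$ with $a\in V^\circ$ nonneutral and $k\ge1$, together with $a[0]v$ and $a[-k]v$ with $a\in V^\circ$ neutral and $k\ge2$. Then $\dim V/K<\infty$.
\end{lemma}
\begin{proof}
We work in the square-bracket structure. By strong generation and induction on weight, $C_2(V)$ is spanned by the $a[-k]v$ with $a\in V^\circ$ and $k\ge2$. Let $x_1,\ldots,x_n$ be a basis of the even part of $V^\circ$ in positive weight, consisting of vectors having a type. Then $R_V$ is a finite module over $S=\C[x_1,\ldots,x_n]$, with support $X_V\subset\C^n$. The space $V/K$ is a quotient of $R_V/\sum_i\xi_iR_V$, where $\xi_i=x_i$ for nonneutral $x_i$, and $\xi_i=\{x_i,\cdot\}$ for neutral $x_i$.

Let $\mathsf D$ be the Weyl algebra of $\C^n$. Each $\xi_i$ induces an endomorphism of the right $\mathsf D$-module $R_V\otimes_S\mathsf D$. The quotient $\mathcal N$ by their images satisfies $\mathcal N\otimes_{\mathsf D}S=R_V/\sum_i\xi_iR_V$.

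Let $H$ be the diagonalizable group generated by $g$, $e^{2\pi\ii L_0}$ and the $e^{z_{(0)}}$. The characteristic variety of $\mathcal N$ consists of covectors at points $x\in X_V^H$ that annihilate the Hamiltonian vectors of the neutral $x_i$. If $\mathcal L$ is the leaf through $x$, these vectors span $(T_x\mathcal L)^H=T_x(\mathcal L^H)$. So the characteristic variety lies in the union of the conormal bundles of the finitely many smooth varieties $\mathcal L^H$. Thus $\mathcal N$ is holonomic, and $\mathcal N\otimes_{\mathsf D}S$ is finite dimensional.
\end{proof}

Choose vectors $v_i\in V_{[n_i]}$, $1\le i\le e$, forming a basis of $V/K$.

\begin{proposition}\label{prop:reduction}
For $v\in V_{[n]}$ there are polynomials $c_i$ in the Laurent coefficients of $P_0'$ and the $P_a$ such that every block satisfies
\begin{equation}\label{eq:reduction}
 \phi(v)=\sum_{n_i\le n}c_i\,\phi(v_i).
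\end{equation}
The pole of $c_i$ along each component of $\cD$ has order at most $n-n_i$. Every germ of a block continues along every path in $\Omega$. A block on a connected open set is determined by the values of the $\phi(v_i)$ at one point.
\end{proposition}
\begin{proof}
For each spanning vector $a[-k]v'$ of $K$ with $k\ge1$, there is a test function $u^{-k}+O(1)$. Equation~\eqref{eq:B1} replaces this vector by vectors of weight lower by at least one, with coefficients having at most simple poles. The test function $1$ removes $a[0]v'$. Induction on weight gives \eqref{eq:reduction} and the bound on poles.

By \eqref{eq:B2} and \eqref{eq:reduction}, the vector $\Psi=(\phi(v_i))_i$ satisfies a linear system
\begin{equation}\label{eq:system}
 \partial_\tau\Psi=A_0\Psi,\qquad\partial_{z_i}\Psi=A_i\Psi,
\end{equation}
with coefficients holomorphic on $\Omega$. This gives uniqueness. On a convex open subset of $\Omega$, extend a germ by integrating \eqref{eq:system} along segments from its base point, and define $\phi(v)$ by \eqref{eq:reduction}. The extension is holomorphic. It satisfies \eqref{eq:B1} and \eqref{eq:B2} by the identity theorem.
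\end{proof}

\begin{proposition}\label{prop:covariance}
Let $\phi$ be a block, $\gamma\in\Gamma(m)$, and $\lambda,\mu\in\Z^r$. Put $\kappa=c/s$. Then the following are blocks:
\begin{align*}
 \phi^\gamma(v)(\tau,z)&=e^{-\pi\ii\kappa B(z,z)}\,
 \phi\bigl(s^{-L[0]}e^{-\kappa z[1]}v\bigr)(\gamma\tau,z/s),\\
 \phi^{\lambda,\mu}(v)(\tau,z)&=e^{\pi\ii(B(\lambda,\lambda)\tau+2B(\lambda,z))}\,
 \phi\bigl(e^{\lambda[1]}v\bigr)(\tau,z+\lambda\tau+\mu).
\end{align*}
Any branch of $\log s$ may be used.
\end{proposition}
\begin{proof}
The operator $A=s^{-L[0]}e^{-\kappa z[1]}$ preserves $V^\circ$ and types. Since $[z[1],Y[a,u]]=Y[z[1]a,u]+u(\alpha\cdot z)Y[a,u]$, we have
$$
 A\Res_uf(u)Y[a,u]v=\Res_u\,s f(su)e^{-c(\alpha\cdot z)u}\,Y[Aa,u]Av .
$$
Because $\gamma\equiv1\pmod m$, the function $f(su)e^{-c(\alpha\cdot z)u}$ is a test function at $(\gamma\tau,z/s)$. This proves \eqref{eq:B1}.

The transformation law of $E_2$ gives $sP_0(su;\tau)=P_0(u;\gamma\tau)-\frac{cs}{2\pi\ii}u$. Write $*'$ for the product at $\gamma\tau$. For $h=h_i$, we have
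$$
 Ah=s^{-1}h-\kappa B(z,h)\one,\qquad
 A\widetilde\omega=s^{-2}\widetilde\omega-\kappa s^{-1}z+\tfrac12\kappa^2B(z,z)\one .
$$
It follows that
\begin{align*}
 A(h*v)&=s^{-1}h*'Av-\kappa B(z,h)Av-\tfrac{c}{2\pi\ii}h[1]Av,\\
 A(\widetilde\omega*v)&=(s^{-2}\widetilde\omega-\kappa s^{-1}z)*'Av+\tfrac12\kappa^2B(z,z)Av
 -\tfrac1{2\pi\ii}\bigl(\kappa L[0]-c\kappa z[1]\bigr)Av .
\end{align*}
In each line, the three terms are obtained by differentiating, respectively, the argument $(\gamma\tau,z/s)$, the exponential factor, and the operator $A$ in the definition of $\phi^\gamma$. This proves \eqref{eq:B2}.

For $A=e^{\lambda[1]}$, the test function $f$ is replaced by $fe^{(\alpha\cdot\lambda)u}$, which is a test function at $(\tau,z+\lambda\tau+\mu)$. Moreover $A(a*v)=Aa*Av$ for neutral $a$, while $Ah=h+B(\lambda,h)\one$ and $A\widetilde\omega=\widetilde\omega+\lambda+\frac12B(\lambda,\lambda)\one$. The same comparison of derivatives applies.
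\end{proof}

\subsection{Convergence of the trace functions}
Define $\pr(\tau,z)=\Im z/\Im\tau\in\R^r$. An \emph{alcove} is a component of the complement of the hyperplanes $\alpha\cdot\xi=n$, for $\alpha\in\Sigma$ and $n\in\Z$. Its inverse image under $\pr$ is called a \emph{tube}. Tubes are convex subsets of $\Omega$.

\begin{proposition}\label{prop:trace}
All the series $Z_M(v)$ converge absolutely when $\pr(\tau,z)$ is near zero. They define a block on the tube over each alcove whose closure contains zero.
\end{proposition}
\begin{proof}
We first check the equations as identities of formal $q$-series. Index the modes of $a$ so that $[L_0,a_n]=-na_n$, and put $X(v)=Y(v,1)$. The Borcherds identity gives
\begin{align*}
 [a_n,X(v)]&=X\bigl(\Res_ue^{nu}Y[a,u]v\bigr),\\
 \sum_{n<\nu}a_nX(v)\pm\sum_{n\ge\nu}X(v)a_n&=X\Bigl(\Res_u\frac{e^{\nu u}}{e^u-1}Y[a,u]v\Bigr),
\end{align*}
where $\pm$ is the parity sign. Write $\langle O\rangle=\str_M O\,g\,e^{2\pi\ii z_{(0)}}q^{L_0-\cc/24}$, so that $\langle X(v)\rangle=Z_M(v)$. Cyclicity gives $\pm\langle X(v)a_n\rangle=\theta^{-1}q^n\langle a_nX(v)\rangle$. Hence
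$$
 (1-\theta^{-1}q^n)\langle a_nX(v)\rangle=Z_M\bigl(\Res_ue^{nu}Y[a,u]v\bigr).
$$
Substitute this in the second identity. For nonneutral $a$ we obtain $Z_M(\Res_uP_a(u)Y[a,u]v)=0$. For neutral $a$, taking $\nu=1$, we obtain
$$
 Z_M(a[0]v)=0,\qquad Z_M(a*v)=\langle a_0X(v)\rangle .
$$
The choices $a=h_i$ and $a=\widetilde\omega$ give \eqref{eq:B2}. Replacing $a$ by $L[-1]^ka$, whose zero mode vanishes for $k\ge1$, gives the remaining cases of \eqref{eq:B1}.

Thus \eqref{eq:reduction} and \eqref{eq:system} hold formally. Restrict $\Im z$ to a compact ball avoiding the hyperplanes $\alpha\cdot\xi=0$. Then $A_0$ is bounded and holomorphic in $q^{1/2}$ on a disc about zero, uniformly in $z$. The first equation in \eqref{eq:system} has a regular singular point at $q=0$, so its formal solution converges uniformly for large $\Im\tau$. By Proposition~\ref{prop:reduction}, the resulting block extends to the tube over the corresponding alcove. The extension has the same periodicity, so its Fourier series converges absolutely on the whole tube. For fixed $\tau$, the domain of absolute convergence is convex in $\Im z$. It therefore contains a neighborhood of zero.
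\end{proof}

\begin{corollary}\label{cor:finite}
If $r=0$, then every $Z_M(v;\tau)$ is $\Gamma$-finite.
\end{corollary}
\begin{proof}
For $v\in V_{[n]}$ with $n\in\Z$ and $\gamma\in\Gamma(m)$, we have $Z_M(v)\circ\gamma=s^nZ_M^\gamma(v)$. The blocks on $\HH$ form a finite-dimensional space.
\end{proof}

\section{Integrality of traces}\label{sec:integral}
We now verify the arithmetic hypothesis of Theorem~\ref{thm:arith}. For $\sigma\in\Aut(\C)$, twisting scalars gives a vertex operator superalgebra $V^\sigma$ and a simple module $M^\sigma$. The algebra $V^\sigma$ is quasi-lisse, since this property says that the locus where the Poisson bracket has rank at most $n$ has dimension at most $n$, for every $n$. We use the same $m$ and $\Sigma$ for all $\sigma$.

The first lemma is the argument of Anderson and Moore \cite{AM}. It was applied to quasi-lisse vacuum characters in \cite{RR}.

\begin{lemma}\label{lem:weights}
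The central charge and the conformal weights of $M$ are rational.
\end{lemma}
\begin{proof}
The character of $M$ lies in $q^\delta\Z[[q^{1/2}]]$ for some $\delta\in\C$. That of $M^\sigma$ is obtained by multiplying by $q^\beta$, where $\beta=\sigma(\delta)-\delta$. Both are $\Gamma$-finite by Corollary~\ref{cor:finite}. Hence the functions $\exp(-2\pi\ii\beta/(\tau+n))$, $n\in\Z$, lie in a finitely generated extension of $\C$. If $\beta\ne0$, they are algebraically independent, because each has an essential singularity where the others are holomorphic. So $\sigma(\delta)=\delta$ for all $\sigma$, and $\delta\in\Q$. Applying this to the simple graded quotient of $V$ gives $\cc\in\Q$.
\end{proof}

Integral forms of vertex operator algebras were studied in \cite{DG}. We cannot assume that $V$ has a form over a number field. We use instead a form over a graded ring whose degree-zero part is $\Z$.

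\begin{proposition}\label{prop:integral}
For each $v\in V$, the Fourier coefficients of $Z_M(v;\tau,z)$ lie in a finitely generated subgroup of $\C$.
\end{proposition}
\begin{proof}
Choose finitely many strong generators $a^i$ of weights $\Delta_i>0$, each having a type. Choose a basis $m_l$ of the lowest weight space $M(0)$ consisting of joint eigenvectors for parity, $g$ and the $h_{i(0)}$. Define the \emph{length} of a word in modes of the generators to be the sum of the corresponding $\Delta_i$. For $k\ge0$, write $a^i_{(k)}a^{i'}$ as a linear combination of normally ordered monomials in the generators and their divided derivatives. These have length at most $\Delta_i+\Delta_{i'}-1$. Let $K$ be the field generated by the finitely many coefficients so obtained and by the matrix entries of the $o(a^i)$ on $M(0)$.

Introduce a variable $t$, and put $b^i=t^{2\Delta_i}a^i$. When the same relations and matrices are written in terms of the $b^i$, every coefficient lies in $Kt^k$ for some $k>0$. Let $A\subset K[t]$ be the ring generated by $t$ and these coefficients. It is a finitely generated graded ring with $A_0=\Z$ and fraction field $K(t)$.

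First, let $\mathcal M\subset M[t]$ be the $A$-span of the vectors
\begin{equation}\label{eq:words}
 b^{i_1}_{-n_1}\cdots b^{i_k}_{-n_k}m_l,\qquad n_1,\ldots,n_k>0 .
\end{equation}
We claim that all modes of the $b^i$ preserve $\mathcal M$. The commutator and iterate formulas have integer coefficients. So, in a word applied to $m_l$, adjacent modes can be interchanged up to sign, modulo an $A$-linear combination of words of smaller length. A mode $b^i_n$ with $n\ge0$ can then be moved to the right. There it kills $m_l$ or replaces it by an $A$-linear combination of the $m_{l'}$. Induction on length proves the claim.

Second, let $M_K$ be the $K$-span of the vectors \eqref{eq:words} at $t=1$. It is stable under the modes of the $a^i$, and it spans $M$ over $\C$. We claim that $\C\otimes_KM_K=M$. Suppose $\sum c_iw_i=0$, with $w_i\in M_K$ homogeneous of the same weight and parity, and with the $c_i$ independent over $K$. Apply any word in modes that sends the $w_i$ to $M(0)$. Their images lie in $\bigoplus_lKm_l$, so they all vanish. Each $w_i$ therefore generates a proper submodule, and $w_i=0$ by simplicity.

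Finally, we may assume that $v$ is an even neutral monomial, say of length $D$. Let $M_\lambda$ be a joint eigenspace of $L_0$, parity, $g$ and the $h_{i(0)}$. The operator $t^{2D}o(v)$ preserves $\mathcal M\cap M_\lambda[t]$. This is a finitely generated $A$-module spanning $M_\lambda\otimes\C(t)$. The eigenvalues of $t^{2D}o(v)$ are thus integral over $A$, and so is its trace on $M_\lambda$. By the second step, this trace lies in $Kt^{2D}$.

The integral closure $\widetilde A$ of $A$ in $K(t)$ is a finite $A$-module, because $A$ is a finitely generated $\Z$-algebra. Its graded submodule $\bigoplus_{k\ge0}(\widetilde A\cap Kt^k)$ is therefore finitely generated. Since $A_0=\Z$, the group $\widetilde A\cap Kt^{2D}$ is finitely generated. It does not depend on $\lambda$. The Fourier coefficients of $Z_M(v)$ are sums of these traces at $t=1$, multiplied by roots of unity of bounded order.
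\end{proof}

Combining Lemmas~\ref{lem:conjugates} and~\ref{lem:weights} with Proposition~\ref{prop:integral}, we obtain a finite decomposition
\begin{equation}\label{eq:decomposition}
 Z_M(v)=\sum_lc_lu_l,\qquad u_l\in\Z[y_1^{\pm1},\ldots,y_r^{\pm1}](\!(q^{1/N})\!),
\end{equation}
in which each $u_l$ is a linear combination of trace functions $Z_{M^\sigma}(v^\sigma)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:finite}, the $u_l$ in \eqref{eq:decomposition} lie in $\cR$. Theorem~\ref{thm:arith} shows that each $Z_M(v)$ is a sum of quasimodular forms for a congruence subgroup, each of depth at most its weight. Choose a level $N$, divisible by $m$, that works for $v_1,\ldots,v_e$. For $r=0$, the coefficients in \eqref{eq:reduction} are sums of modular forms for $\Gamma(m)$. So $N$ works for all $v$.

It remains to determine the weights and depths. Let $\gamma\in\Gamma(N)$ and $\tau_0\in\HH$. The block $Z_M^\gamma$ is determined linearly by the numbers $(c\tau_0+d)^{-n_i}Z_M(v_i;\gamma\tau_0)$. By \eqref{eq:quasi}, $Z_M^\gamma=\Pi(c,d)$ for a rational function $\Pi$ with values in the space of blocks, whose denominator is a power of $c\tau_0+d$. The bottom rows of $\Gamma(N)$ are Zariski dense in $\C^2$. Thus $\Pi$ is independent of $\tau_0$, and so it is a polynomial. Let $p$ be its degree and $\Pi_w$ its homogeneous components.

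For $v\in V_{[n]}$ we now have $Z_M(v;\gamma\tau)=\sum_ws^n\Pi_w(c,d)(v)(\tau)$. Compare homogeneous components with \eqref{eq:quasi}. The weights occurring in $Z_M(v)$ are $n+w$ with $0\le w\le p$, and the polynomial \eqref{eq:quasi} in weight $n+w$ is divisible by $s^n$. This divisibility says that the depth is at most $w$.
\end{proof}

\section{Theta decomposition of flavored trace functions}\label{sec:flavored}
We first continue the trace functions to $\HH\times\C^r$. We then clear their poles and apply Theorem~\ref{thm:arith} to the coefficients in a theta decomposition.

\subsection{Meromorphic continuation}
Fix $N$. Call a holomorphic function on a tube \emph{integral} if it has a Fourier expansion in the monomials $q^{n/N}y^\mu$ with integer coefficients. We use the P\'olya--Carlson theorem \cite{Ca}: a series in $\Z[[x]]$ that converges for $|x|<1$ and continues across an arc of the unit circle equals $P(x)/(1-x^a)^b$, with $P\in\Z[x]$ and positive integers $a,b$.

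\begin{lemma}\label{lem:single}
An integral function on a tube that continues along every path in $\Omega$ is single-valued on $\Omega$.
\end{lemma}
\begin{proof}
Let $F$ be integral over an alcove $C$. Let $C'$ be adjacent to $C$ along a facet in the hyperplane $\alpha\cdot\xi=n$. Choose a basis $x,w_1,\ldots,w_r$ of the group of monomials such that $q^{-n}y^\alpha$ is a power of $x$ and $|x|<1$ over $C$. Over the facet, $\cD$ is given by requiring $x$ to lie in a finite set $Z$ of roots of unity.

Over a neighborhood of a point of the facet, choose a product of an annulus $1-\epsilon<|x|<1+\epsilon$ with annuli in the $w_i$. Continue $F$ along paths in the $x$-annulus that avoid $Z$. It remains a single-valued function of $w$, and its Laurent coefficients $F_\nu(x)$ in $w$ continue along the same paths. For $|x|<1$, each $F_\nu$ is a convergent Laurent series with integer coefficients, so it has only finitely many negative powers. The P\'olya--Carlson theorem makes $F_\nu$ rational, and its expansion in $|x|>1$ again has integer coefficients. Thus all continuations of $F$ across the facet agree, and they are integral over $C'$.

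A path between tubes can be deformed in $\Omega$ so that its projection meets the hyperplanes only finitely often, transversally and in facets. By induction, every branch of $F$ on every tube is integral. Every branch therefore has trivial monodromy around the points of $\cD$ over the adjacent facets. Each component of $\cD$ contains such points. Since $\HH\times\C^r$ is simply connected, the conjugates of these small loops generate $\pi_1(\Omega)$.
\end{proof}

For a complex symmetric matrix $B$ and $X=(\lambda,\mu)\in(\Z^r)^2$, define the operators of weight zero and index $B$ by
\begin{align*}
 (F|\gamma)(\tau,z)&=e^{-\pi\ii cB(z,z)/s}F(\gamma\tau,z/s),\\
 (F|[X])(\tau,z)&=e^{\pi\ii(B(\lambda,\lambda)\tau+2B(\lambda,z)+B(\lambda,\mu))}F(\tau,z+\lambda\tau+\mu).
\end{align*}
They satisfy the relations of the Jacobi group \cite{EZ}:
\begin{equation}\label{eq:jacobi}
 F|[X]|\gamma=F|\gamma|[X\gamma],\qquad
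 F|[X]|[X']=e^{\pi\ii(B(\lambda,\mu')-B(\mu,\lambda'))}F|[X+X'].
\end{equation}
Call $F$ \emph{Jacobi-finite of index $B$} if the functions $F|[X]|\gamma$ span a finite-dimensional space. This space is stable under both kinds of operators.

\begin{proposition}\label{prop:meromorphic}
Each $Z_M(v)$ continues to a meromorphic function on $\HH\times\C^r$, with poles in $\cD$, that is Jacobi-finite of index $B$. The matrix $B$ is rational.
\end{proposition}
\begin{proof}
By Propositions~\ref{prop:reduction} and~\ref{prop:trace}, the $u_l$ in \eqref{eq:decomposition} continue along all paths in $\Omega$. They are single-valued by Lemma~\ref{lem:single}. Hence $Z_M$ is a block on all of $\Omega$.

Near a point lying on only one component of $\cD$, let $t=\alpha\cdot z-n\tau-n'$ be its equation. Choose $h\in\C^r$ with $\alpha\cdot h=1$, and use coordinates in which $\partial_t$ is the derivative along $h$. The vector $h*v_i$ involves only weights at most $n_i+1$. By the bound on poles in Proposition~\ref{prop:reduction}, the vector $\widetilde\Psi=(t^{n_i}Z_M(v_i))_i$ satisfies
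$$
 |\partial_t\widetilde\Psi|\le C|t|^{-1}|\widetilde\Psi|
$$
locally uniformly. The $Z_M(v_i)$ therefore grow at most like a power of $1/|t|$, so they have at most poles along $\cD$. Meromorphy at the intersections of components follows from extension across subsets of codimension two. Equation~\eqref{eq:reduction} gives it for all $v$.

The blocks on $\Omega$ form a finite-dimensional space. The function $Z_M(v)|[X]$ is a constant multiple of $Z_M^{\lambda,\mu}(e^{-\lambda[1]}v)$. For a block $\phi$ on $\Omega$, a vector $v'\in V_{[n]}$ with $n\in\Z$, and $\gamma\in\Gamma(m)$, we have
$$
 \phi(v')|\gamma=\sum_{l=0}^n\frac{c^ls^{n-l}}{l!}\,\phi^\gamma(z[1]^lv').
$$
Thus the $Z_M(v)|[X]|\gamma$ are combinations of finitely many fixed functions, with coefficients polynomial in $(\tau,z)$ of bounded degree. Since $\Gamma(m)$ has finite index, $Z_M(v)$ is Jacobi-finite.

Apply this to the flavored character of $M$, which is nonzero. On the span of its translates, the commutator of $[(\lambda,0)]$ and $[(0,\mu)]$ is the scalar $e^{\pm2\pi\ii B(\lambda,\mu)}$. Taking determinants shows that this is a root of unity. Hence $B$ is rational.
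\end{proof}

\subsection{The formula of Weyl--Kac type}
\begin{proof}[Proof of Theorem~\ref{thm:flavored}]
Since $B$ is rational, all $Z_{M^\sigma}(v^\sigma)$ have the same index $B$. So the $u_l$ in \eqref{eq:decomposition} are meromorphic and Jacobi-finite of index $B$, with poles in $\cD$.

First, we clear the poles. The components of $\cD$ form finitely many orbits under the translations $z\mapsto z+\lambda\tau+\mu$. By Jacobi-finiteness, the orders of the poles of the $u_l$ are bounded. Choose $\Theta=\prod_{l=1}^\ell\varphi(\tau,\alpha_l\cdot z)$ such that every $\Theta u_l$ is holomorphic, $6$ divides $\ell$, and $B'$ is positive definite. Fix one $u_l$, and put $G=\Delta^{\ell/6}\Theta u_l$. It is holomorphic on $\HH\times\C^r$ and Jacobi-finite of index $B'$. It has an expansion
$$
 G=\sum_{\mu\in\Z^r}C_\mu(\tau)\,q^{Q(\mu)}y^\mu,
$$
where each $C_\mu$ is holomorphic on $\HH$ and lies in $\Z(\!(q^{1/N'})\!)$ for some $N'$. It suffices to write $G$ as a finite sum of terms $C(\tau)\sum_\mu p(\mu)q^{Q(\mu)}y^\mu$, with $p$ a quasi-polynomial and $\eta^rC$ quasimodular for a congruence subgroup.

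Second, we show that $C_\mu$ is quasi-polynomial in $\mu$. Let $W$ be the span of the translates of $G$. Choose $N_0$ such that $N_0B'$ has even integer entries. By \eqref{eq:jacobi}, the group $(N_0\Z^r)^2$ acts on $W$, and the characters occurring in $W$ form a finite $\Gamma$-stable set. They are all fixed by $T^n$ and $U^n$ for some $n\ge1$, which forces their $n$th powers to be trivial. So the commuting operators $[(\lambda,0)]$, $\lambda\in nN_0\Z^r$, are unipotent on $W$. Now
$$
 G|[(\lambda,0)]=\sum_\mu C_{\mu-B'\lambda}\,q^{Q(\mu)}y^\mu .
$$
It follows that $C_\mu$ is polynomial in $\mu$, of degree at most $k=\dim W$, on each coset of $L=nN_0B'\Z^r\subset\Z^r$. In the space of all quasi-polynomials of this kind, choose a basis $p_i$ dual to evaluation at suitable points $\mu_i$. Then
\begin{equation}\label{eq:theta}
 G=\sum_iC_{\mu_i}(\tau)\sum_\mu p_i(\mu)q^{Q(\mu)}y^\mu .
\end{equation}

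Third, we prove that $\Delta^k\eta^rC_{\mu_i}$ is $\Gamma$-finite. For $\nu\in\Z^r/L$, set $\vartheta_\nu=\eta^{-r}\sum_{\mu\in\nu+L}q^{Q(\mu)}y^\mu$. By the classical transformation law of theta series, the $\vartheta_\nu$ are invariant in index $B'$ under a subgroup $\Gamma'$ of finite index. Let $\mathsf A$ be the span of the operators $z^a\partial_z^b$ with $|a|+|b|\le k$. For fixed $\tau$, the functions $z^a\partial_z^b\vartheta_\nu$ are linearly independent. Indeed, the monomials $z^a$ are independent over periodic functions, and the $\partial_z^b\vartheta_\nu$ are distinguished by their Fourier coefficients.

Rewrite \eqref{eq:theta} as $G=\sum_\nu D_\nu(\tau)\vartheta_\nu$, with $D_\nu:\HH\to\mathsf A$. The coordinates of the $D_\nu$ span the same space as the functions $\eta^rC_{\mu_i}$. For $\gamma\in\Gamma'$, the chain rule gives
$$
 G|\gamma=\sum_\nu\varsigma_{\gamma,\tau}\bigl(D_\nu(\gamma\tau)\bigr)\vartheta_\nu,
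$$
where $\varsigma_{\gamma,\tau}$ is the automorphism $z\mapsto z/s$, $\partial_z\mapsto s\partial_z+2\pi\ii cB'z$ of the Weyl algebra. By the linear independence just proved, the functions $\tau\mapsto\varsigma_{\gamma,\tau}(D_\nu(\gamma\tau))$ span a finite-dimensional space. The inverse automorphism is $z\mapsto sz$, $\partial_z\mapsto s^{-1}\partial_z-2\pi\ii cB'z$. Hence the matrix of $s^{12k}\varsigma_{\gamma,\tau}^{-1}$ on $\mathsf A$ is polynomial in $\tau$, of degree at most $13k$. The functions $(\Delta^kD_\nu)\circ\gamma$ therefore span a finite-dimensional space, as required.

Finally, $\Delta^k\eta^rC_{\mu_i}$ has an integral expansion. By Theorem~\ref{thm:arith}, it is a sum of quasimodular forms for a congruence subgroup. Divide \eqref{eq:theta} by $\Delta^{\ell/6}\Theta$ and sum over the terms of \eqref{eq:decomposition}. This gives \eqref{eq:weylkac}. The assertions on convergence and on $B$ are Propositions~\ref{prop:trace} and~\ref{prop:meromorphic}.
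\end{proof}

\end{document}
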